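# Jittered sampling and the logarithm in the discrepancy of balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the 1980s Beck used jittered sampling to construct $N$ points on the $d$-dimensional torus or sphere whose discrepancy with respect to balls is $O(N^{\frac12-\frac1{2d}}\sqrt{\log N})$. We show that this bound is not sharp. We lower the exponent of the logarithm on every torus of dimension $d\ge2$ and on every sphere of dimension $d\ge3$. We also show that on the torus the factor $\sqrt{\log N}$ is necessary for every equal-volume stratified sample, and for every point set when the target measure may have a general bounded density. As a consequence, the combinatorial discrepancy of Euclidean balls has the exact order $N^{\frac12-\frac1{2d}}\sqrt{\log N}$ for every $d\ge2$.

## 1. Introduction

Fix $d\ge2$ and put
$$\alpha=\frac12-\frac1{2d}.$$
A *ball* is a closed Euclidean ball in $\mathbb R^d$, a closed ball of radius less than $1/2$ in $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, or a closed cap in $\mathbb S^d$. For a finite signed measure $\nu$, let $\|\nu\|_*=\sup_B|\nu(B)|$, where $B$ runs over all balls. We identify an $N$-point set $P$ with its counting measure. Its discrepancy with respect to a probability measure $\mu$ is
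$$D(P,\mu)=\|P-N\mu\|_*.$$
We write $D(P)$ when $\mu$ is the uniform measure.

An equal-volume *stratified sample* consists of one uniform random point from each of $N$ cells of equal volume that partition the space, chosen independently. *Jittered sampling* uses cells of diameter $O(N^{-1/d})$, such as the cubes of a grid. Kiderlen and Pausinger [KP] showed that the grid is not the best partition for the expected $L_2$-discrepancy of anchored boxes. They asked about other norms, and whether stratification can improve the order of magnitude. We study these questions for the maximal discrepancy of balls, where jittered sampling has given the best known bound among *all* point sets.

### Previous results

On $\mathbb T^d$ and $\mathbb S^d$,
$$N^\alpha\lesssim\inf_{|P|=N}D(P)\lesssim N^\alpha\sqrt{\log N}.\tag{1}$$
The lower bounds are due to Beck and, on the torus, also to Montgomery [Mo], following work of Schmidt [S]. The upper bounds come from Beck's jittered sampling argument [B]. See [BC, Theorems 18C, 24C, 24D], and [BCCGT] for metric measure spaces. The recent paper [BEGLM] records that it is unknown whether the logarithm can be removed. To my knowledge its exponent has not been lowered before.

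The same gap occurs in the combinatorial problem. Define
$$\operatorname{disc}(N)=\max_{X\subset\mathbb R^d,\ |X|\le N}\ \min_{\chi:X\to\{\pm1\}}\ \sup_B\Big|\sum_{x\in X\cap B}\chi(x)\Big|.$$
The known bounds are
$$N^\alpha\lesssim\operatorname{disc}(N)\lesssim N^\alpha\sqrt{\log N}.\tag{2}$$
The lower bound already holds for half-spaces [A, CMS]. The upper bound is due to Matoušek, Welzl and Wernisch [MWW]. The logarithm can be removed for half-spaces [M1] and for triangles in the plane [T]. It was known to be necessary for certain abstract set systems with the same dual shatter exponent as balls [M2, ARS].

### New results

**Theorem 1 (torus).** For $d\ge2$ and every $N\ge2$ there is an $N$-point set $P\subset\mathbb T^d$ with
$$D(P)\lesssim (N\log N)^{\frac12-\frac1{2d}}.$$

**Theorem 2 (sphere).** For $d\ge3$ and every $N\ge2$ there is an $N$-point set $P\subset\mathbb S^d$ with
$$D(P)\lesssim N^{\alpha}(\log N)^{\frac12-\frac1{80d^2}}.$$
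The same bound holds for the uniform measure on $[0,1]^d$ and all Euclidean balls.

**Theorem 3 (where the logarithm is necessary).** For $d\ge2$ there is $c>0$ such that the following hold for all large $N$.

(a) Let $P$ consist of $N$ independent random points of $\mathbb T^d$ whose laws sum to $N$ times Lebesgue measure. This includes every equal-volume stratified sample. Then
$$\mathbb P\big(D(P)\le cN^\alpha\sqrt{\log N}\big)\le e^{-cN}.$$

(b) There is a probability density $\rho$ on $\mathbb T^d$, depending on $N$, with $\frac12\le\rho\le\frac32$, such that *every* $N$-point set satisfies $D(P,\rho\,dx)\ge cN^\alpha\sqrt{\log N}$.

**Theorem 4 (combinatorial discrepancy).** For every $d\ge2$,
$$\operatorname{disc}(N)\asymp N^{\frac12-\frac1{2d}}\sqrt{\log N}.$$
In particular, the combinatorial discrepancy of discs in the plane is $\Theta(N^{1/4}\sqrt{\log N})$.

### Methods

For Theorem 1 we shrink the cells of jittered sampling. This lowers the variance and introduces a bias, which curvature keeps small. Randomly perturbed grids are a standard model, and their mean square discrepancy is studied in [CT, BBT].

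On the sphere, the boundary of a cap can follow the layers of a lattice closely and produce a large bias. For Theorem 2 we therefore use many small lattice patches. We rotate them so that any sphere is tangent to a given family of lattice planes in only a few patches.

Theorems 3 and 4 follow from one estimate, which says that measures of discrepancy $o(N^\alpha\sqrt{\log N})$ have metric entropy $o(N)$ at the scale $N^{-1/d}$. Volume and Gaussian measure are established sources of lower bounds for hereditary discrepancy; see [DNTT] and the recent solution of Tusnády's problem for boxes [We, Wn]. Our estimate uses Gaussian thresholding and a fourth moment bound.

**Conventions.** Implied constants depend only on $d$, and in Section 4 also on the fixed measure. We may assume that $N$ is large. We write $e(t)=e^{2\pi it}$. The product Fejér kernel $F_K$ on $\mathbb T^d$ is defined by $\widehat F_K(k)=\prod_i(1-|k_i|/K)_+$. It is nonnegative, has integral $1$, and satisfies
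$$\int_{|x|>s}F_K\lesssim \frac1{Ks}.\tag{3}$$
The standard Bessel function asymptotics give, for a ball $B_r$ of radius $r$,
$$|\widehat{1_{B_r}}(\xi)|\lesssim r^{\frac{d-1}2}|\xi|^{-\frac{d+1}2},\qquad \int_{1/10}^{1/5}|\widehat{1_{B_r}}(\xi)|^2\,dr\asymp|\xi|^{-d-1},\tag{4}$$
the second for large $|\xi|$. The probabilistic inequalities we use can be found in [BLM].

## 2. Two rounding lemmas

Both lemmas are standard. The first is Beck's transference principle.

**Lemma 5.** Let $\mu$ be an absolutely continuous probability measure on $\mathbb R^d$. For every $N\ge1$, any set of full $\mu$-measure contains an $N$-point set $P$ with
$$D(P,\mu)\le1+\sum_{j\ge1}2^{1-j}\operatorname{disc}(2^jN)\lesssim N^\alpha\sqrt{\log 2N}.$$
On $\mathbb T^d$ the same holds with an additional factor $2^d$.

*Proof.* By the Vapnik–Chervonenkis uniform law of large numbers, for large $s$ there is a set $P_s$ of $2^sN$ points with $D(P_s,\mu)\le2^s$.

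Given a set $P_j$ of $2^jN$ points, colour it with discrepancy at most $\delta_j=\operatorname{disc}(2^jN)$. Testing with a large ball shows that the sizes of the colour classes differ by at most $\delta_j$. Recolour at most $\delta_j/2$ points to make the sizes equal, and let $P_{j-1}$ be one class. Then
$$D(P_{j-1},\mu)\le\tfrac12D(P_j,\mu)+\delta_j.$$
Iterate down to $P_0$ and apply (2).

For the torus, identify $\mathbb T^d$ with $[0,1)^d$. A toral ball is then the trace on this cube of at most $2^d$ disjoint Euclidean balls. ∎

**Lemma 6.** Let $X_1,\dots,X_M$ be independent points of $\mathbb R^d$ or $\mathbb T^d$, with laws $\nu_i$ carried by connected sets $S_i$. Suppose that the boundary of each ball meets at most $V$ of the $S_i$. Then
$$\mathbb E\Big\|\sum_i(\delta_{X_i}-\nu_i)\Big\|_*\lesssim\sqrt{V\log 2M}.$$

*Proof.* Take independent copies $X_i'$ and independent random signs $\epsilon_i$. By symmetrization, the left side is at most
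$$\mathbb E\sup_B\Big|\sum_i\epsilon_i\big(1_B(X_i)-1_B(X_i'))\Big|.$$
Condition on the points. Balls cut out only $(2M)^{O(1)}$ subsets of them. Each sum has at most $V$ nonzero coefficients, all equal to $\pm1$. The maximal inequality for subgaussian variables finishes the proof. ∎

## 3. Proof of Theorem 1

First let $N=m^d$, and put $\varepsilon=(\log N)^{-1/d}$. Around each point of $m^{-1}\mathbb Z^d/\mathbb Z^d$ take the centred axis-parallel cube of side $\varepsilon/m$. Let $P$ consist of one independent uniform point from each cube.

Let $\nu=\mathbb EP$, also regarded as a periodic measure on $\mathbb R^d$. Its Fourier coefficients vanish off $m\mathbb Z^d$, and
$$|\widehat\nu(mk)|\le N\prod_i\min\big(1,(\varepsilon|k_i|)^{-1}\big).$$
By Parseval's identity and (4), every Euclidean ball $B$ of radius at most $1$ satisfies
$$\big|\nu(B)-N|B|\big|\lesssim m^{\frac{d-1}2}\sum_{k\ne0}|k|^{-\frac{d+1}2}\prod_i\min\big(1,(\varepsilon|k_i|)^{-1}\big)\lesssim(m/\varepsilon)^{\frac{d-1}2}.\tag{5}$$
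Indeed, the terms with $|k|\le1/\varepsilon$ contribute $O(\varepsilon^{-(d-1)/2})$ to the sum. For $j\ge0$, those with $2^j<\varepsilon|k|\le2^{j+1}$ contribute
$$O\big((2^j/\varepsilon)^{-(d+1)/2}((j+1)/\varepsilon)^d\big).$$

The small cubes that meet $\partial B$ lie in a shell of thickness $O(\varepsilon/m)$, and each has $\nu$-mass $1$. Apply (5) to the two balls bounding the shell. The number of these cubes is then
$$V\lesssim\varepsilon m^{d-1}+(m/\varepsilon)^{\frac{d-1}2}\lesssim\varepsilon m^{d-1}.$$
Lemma 6 and (5) now give
$$\mathbb ED(P)\lesssim m^{\frac{d-1}2}\Big(\varepsilon^{-\frac{d-1}2}+\sqrt{\varepsilon\log N}\Big)=2(N\log N)^\alpha.$$

For general $N$, take $m=\lfloor N^{1/d}\rfloor$ and supply the remaining $O(N^{1-1/d})$ points by Lemma 5. They add $o(N^\alpha)$ to the discrepancy. ∎

## 4. Proof of Theorem 2

We prove the following more general statement.

**Proposition 7.** Let $d\ge3$ and let $\Omega\subset[0,1]^d$ be a compact convex body. Let $\mu$ be a probability measure on $\Omega$ whose density $\rho$ is positive and Lipschitz on $\Omega$. Then there are $N$-point sets $P\subset\Omega$ with
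$$D(P,\mu)\lesssim N^\alpha(\log N)^{\frac12-\frac1{80d^2}}.$$

This contains the statement about the cube. For the sphere, map each hemisphere onto a ball $\Omega\subset[0,1]^d$ by a stereographic projection and a similarity. The image of the uniform measure has a smooth positive density on $\Omega$.

Caps become balls, half-spaces, or complements of open balls. By monotone limits and complementation, a signed measure $\nu$ of total mass zero has absolute value at most $\|\nu\|_*$ on each of these sets. Using $\lfloor N/2\rfloor$ points in one hemisphere and $\lceil N/2\rceil$ in the other therefore gives Theorem 2.

### 4.1. A field of rotations with few tangencies

**Lemma 8.** Let $d\ge3$, let $b,K\ge2$ be integers, and put $h=b^{-2}$ and $\mathcal G=\{0,h,\dots,1-h\}^d$. There are orthogonal matrices $U_x$, $x\in\mathcal G$, with the following property.

Let $k\in\mathbb Z^d$ with $0<|k|_\infty<K$, and put $v_x=U_xk/|k|$. For all $z\in\mathbb R^d$, $t\in\mathbb R$ and $T\ge1$, the number of $x\in\mathcal G$ satisfying
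$$|x-z-tv_x|\le Th(1+|t|),\qquad \big||x-z|-|t|\big|\le\sqrt d\,h\tag{6}$$
is $O(K^{4d^2}T^{2d-1})$.

*Proof.* **Construction.** For a uniform random unit vector $\omega$ and a fixed $k$, the probability that $|\omega\cdot k|<\gamma|k|$ is $O(\gamma)$. So for some $\gamma\asymp K^{-d}$ there is a unit vector $\omega$ with $|\omega\cdot k|\ge\gamma|k|$ for all the relevant $k$. Let $U$ be an orthogonal matrix with last row $\omega$. Put $\eta=\gamma/C$, where $C$ is a large constant.

Let $\ell=d-1\ge2$. For $i\le\ell$ write
$$x_i=\sigma_i+\sigma_i'/b,\qquad \sigma_i,\sigma_i'\in\{0,1/b,\dots,1-1/b\}.$$
Call $\sigma_i$ the *coarse digit* of $x_i$ and give it weight $1$. Call $\sigma_i'$ the *fine digit* and give it weight $1/b$. Arrange the $2\ell$ digits in $\ell$ ordered pairs:
$$(\sigma_1,\sigma_2),\ (\sigma_2',\sigma_3),\ \dots,\ (\sigma_{\ell-1}',\sigma_\ell),\ (\sigma_\ell',\sigma_1').$$
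For $d=3$ the list is $(\sigma_1,\sigma_2),(\sigma_2',\sigma_1')$. The two digits in each pair belong to different coordinates, which is where we need $d\ge3$. The coarse digit of each coordinate occurs in an earlier pair than its fine digit.

Let $G_i(\theta)$ be the rotation
$$(u_i,u_d)\mapsto(u_i\cos\theta+u_d\sin\theta,\ u_d\cos\theta-u_i\sin\theta)$$
that fixes the other coordinates. Start from $U$ and go through the pairs in order. Suppose the current pair $(\sigma,\tau)$ belongs to coordinates $p,q$ and has weights $w_p,w_q$. Multiply the current matrix on the left by
$$G_q(-\eta w_q\sigma)\,G_p(\eta w_p\tau).$$
The final matrix is $U_x$. It does not depend on $x_d$.

All the angles are at most $\eta$ in absolute value. Hence the last coordinate of the image of $k/|k|$ has absolute value at least $\gamma/2$ at every stage.

**Counting the digits.** Fix the digits in all pairs before $(\sigma,\tau)$. We claim that (6) leaves $O((T/\eta^2)^2)$ possibilities for $(\sigma,\tau)$.

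Let $u$ be the image of $k/|k|$ before this step. It is determined by the fixed digits. After the step, its coordinates $p$ and $q$ are $w_pf$ and $w_qg$, where
$$\begin{aligned}
w_pf(\sigma,\tau)&=u_p\cos(\eta w_p\tau)+u_d\sin(\eta w_p\tau),\\
w_qg(\sigma,\tau)&=u_q\cos(\eta w_q\sigma)-\big(u_d\cos(\eta w_p\tau)-u_p\sin(\eta w_p\tau)\big)\sin(\eta w_q\sigma).
\end{aligned}$$

If $\sigma$ is coarse, the later digits change $x_p$ and $(v_x)_p$ by $O(1/b)$. If $\sigma$ is fine, they change neither. In both cases the change is $O(w_p/b)$, and $h\le w_p/b$. The same holds for $q$. Divide coordinates $p$ and $q$ of the first condition in (6) by $w_p$ and $w_q$. It follows that
$$\Phi(\sigma,\tau)=(\sigma-tf,\ \tau-tg)$$
lies within $O(T(1+|t|)/b)$ of a point determined by $z$ and the fixed digits.

On $[0,1]^2$, differentiation gives
$$\Phi'=\begin{pmatrix}1&-t\eta u_d\\ t\eta u_d&1\end{pmatrix}+O(|t|\eta^2).$$
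The displayed matrix is constant and multiplies all lengths by $\sqrt{1+t^2\eta^2u_d^2}$. Since $|u_d|\ge\gamma/2=C\eta/2$, the error is at most half of this factor when $C$ is large. Therefore
$$|\Phi(y)-\Phi(y')|\gtrsim\eta^2(1+|t|)\,|y-y'|\qquad(y,y'\in[0,1]^2).$$
The admissible pairs $(\sigma,\tau)$ thus form a set of diameter $O(T/(\eta^2b))$, which proves the claim.

Applying the claim $\ell$ times leaves $O((T/\eta^2)^{2d-2})$ possibilities for $(x_1,\dots,x_{d-1})$.

**The last coordinate.** Let $x,\tilde x$ satisfy (6) and differ only in coordinate $d$. They have the same vector $v=v_x$.

If $|t|\le1$, then $|x_d-\tilde x_d|\le4Th$. If $|t|>1$, the two conditions in (6) give
$$x_d+\tilde x_d-2z_d=2tv_d+O(Th|t|),\qquad (x_d-\tilde x_d)(x_d+\tilde x_d-2z_d)=O(h|t|).$$
Since $|x_d-\tilde x_d|\le1$ and $|v_d|\ge\gamma/2$, it follows that $|x_d-\tilde x_d|\lesssim Th/\gamma$.

So there are $O(T/\gamma)$ possibilities for $x_d$. As $\eta\asymp\gamma\asymp K^{-d}$, the total count is as stated. ∎

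### 4.2. An oscillatory integral

**Lemma 9.** Let $Q$ be a cube of side $h$ and let $K\ge1$. Let $a$ be smooth and supported in $Q$, with derivatives of each order $j\ge0$ bounded by $O_j((K/h)^j)$. Let $|v|=1$ and $\lambda\gtrsim h^{-2}$. For a ball $B$ with centre $z$ and radius $r>0$, put
$$I=\int_Ba(y)\,e(\lambda v\cdot y)\,dy.$$
Then the following hold for every integer $J\ge0$.

1. If $Q\cap\partial B=\emptyset$, then $|I|\lesssim_Jh^d(Kh)^J$.
2. In all cases $|I|\lesssim Kh^{d+1}$.
3. Let $y_0\in Q\cap\partial B$, $\mathbf n=(y_0-z)/r$ and $\beta=\min_\pm|v\pm\mathbf n|$. If $\beta\ge4\sqrt d\,h/r$, then $|I|\lesssim_JKh^{d+1}(Kh/\beta)^J$.

*Proof.* For part 1, integrate by parts $J$ times in the direction $v$. For part 2, integrate by parts once and use that $Q\cap\partial B$ has area $O(h^{d-1})$.

For part 3, choose a unit vector $w\perp\mathbf n$ with $v\cdot w=\sqrt{1-(v\cdot\mathbf n)^2}\ge\beta/\sqrt2$. The vector field
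$$X(y)=r^{-1}(w\mathbf n^{\mathsf T}-\mathbf nw^{\mathsf T})(y-z)$$
is tangent to $\partial B$, and $X(y_0)=w$. On $Q$ we have $|X-w|\le\beta/4$, so $v\cdot X\ge\beta/3$. The field is affine, and its derivative has norm $1/r\le\beta/h$.

Hence the derivatives of order $j$ of $Y=X/(v\cdot X)$ are $O_j(\beta^{-1}h^{-j})$ on $Q$. Since $v\cdot Y=1$ and $Y$ is tangent to $\partial B$, the divergence theorem gives
$$I=-\frac1{2\pi i\lambda}\int_B\operatorname{div}(aY)\,e(\lambda v\cdot y)\,dy.$$
The new amplitude satisfies the same bounds as $a$, multiplied by $O(K/(\lambda\beta h))=O(Kh/\beta)$. Do this $J$ times and then apply part 2. ∎

### 4.3. Proof of Proposition 7

Put
$$R=N^{1/d},\quad b=\lceil R^{1/4}\rceil,\quad h=b^{-2}\asymp R^{-1/2},\quad K=\big\lceil(\log N)^{1/(13d^2)}\big\rceil,\quad\varepsilon=K^{-1/2}.$$
By (3), $\theta:=\int_{[-\varepsilon,\varepsilon]^d}F_K=1-O(\varepsilon)$.

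For each grid cube $Q=x+[0,h]^d$ contained in $\Omega$, put
$$U_Q=U_x,\qquad \rho_Q=\min_Q\rho,\qquad R_Q=(\theta N\rho_Q)^{1/d}\asymp R.$$
Let $Q^\circ$ be the concentric cube of side $(1-\varepsilon)h$. Choose a smooth function $0\le a_Q\le1$, supported in $Q$ and equal to $1$ on $Q^\circ$, whose derivatives of order $j$ are $O_j((\varepsilon h)^{-j})$. Define a measure $\nu$ on $\Omega$ by the nonnegative density
$$N\rho(y)+N\sum_Q\rho_Q\,a_Q(y)\big(F_K(R_QU_Q^{\mathsf T}y)-1\big).$$

**The bias.** We show that
$$\Delta:=\|\nu-N\mu\|_*\lesssim K^{6d^2}N^\alpha.\tag{7}$$
Fix a ball $B$ with centre $z$ and radius $r>0$, and a frequency $k$ with $0<|k|_\infty<K$. Let
$$I_Q=\int_Ba_Q(y)\,e\big(R_Q(U_Qk)\cdot y\big)\,dy.$$
By part 1 of Lemma 9, the cubes that miss $\partial B$ contribute $O((Kh)^{d+1})$ to $\sum_Q|I_Q|$.

For each remaining cube, choose a point of $Q\cap\partial B$ and define $\beta_Q$ as in part 3, with $v=U_Qk/|k|$. If $\beta_Q\le Th(1+1/r)$ with $T\ge1$, then the corner $x$ of $Q$ satisfies (6) with $t=r$ or $t=-r$, and with $O(T)$ in place of $T$. By Lemma 8 there are $O(K^{4d^2}T^{2d-1})$ such cubes.

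Use part 2 for the cubes with $\beta_Q\le4\sqrt d\,h(1+1/r)$. Group the others by the condition
$$T<\frac{\beta_Q}{h(1+1/r)}\le2T,\qquad T=4\sqrt d\cdot2^j,\quad j\ge0,$$
and use part 3 with $J=2d$. This gives
$$\sum_Q|I_Q|\lesssim K^{4d^2+1}h^{d+1}\Big(1+\sum_TT^{2d-1}(K/T)^{2d}\Big)\lesssim K^{4d^2+2d+1}h^{d+1}.$$
There are $O(K^d)$ frequencies, $|\widehat F_K|\le1$, and $Nh^{d+1}\asymp N^\alpha$. This proves (7).

**Rounding $\nu$ to points.** Consider the lattice cells $R_Q^{-1}U_Q(l+[-\frac12,\frac12]^d)$, $l\in\mathbb Z^d$, that lie in $Q^\circ$. Call $R_Q^{-1}U_Q(l+[-\varepsilon,\varepsilon]^d)$ the *core* of such a cell.

On a core, the density of $\nu$ is at least $N\rho_QF_K(R_QU_Q^{\mathsf T}y)$. The integral of this function over the core is $N\rho_QR_Q^{-d}\theta=1$. Hence
$$\nu=\nu_1+\dots+\nu_M+\nu',$$
where the $\nu_i$ are probability measures on the $M$ cores and $\nu'\ge0$.

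Since $1/R\lesssim\varepsilon h$, the number of cores in $Q$ lies between $(1-O(\varepsilon))R_Q^dh^d$ and $R_Q^dh^d$. Also $\sum_Q\rho_Qh^d$ lies between $1-O(h)$ and $1$. Thus $0<N-M\lesssim\varepsilon N$.

The cores meeting a given sphere lie in a shell of thickness $O(\varepsilon/R)$. Every sphere has area $O(1)$ inside $[0,1]^d$, so this shell has $\mu$-measure $O(\varepsilon/R)$. By (7), the number of these cores is $O(\varepsilon R^{d-1}+\Delta)=O(\varepsilon R^{d-1})$. Lemma 6 therefore replaces $\nu_1+\dots+\nu_M$ by $M$ points, with error $O(N^\alpha\sqrt{\varepsilon\log N})$.

The mass of $\nu'$ differs from $N-M$ by at most $\Delta$. Rescaling $\nu'$ to have mass $N-M$ costs at most $\Delta$. Lemma 5 then replaces it by $N-M$ points, with error $O((\varepsilon N)^\alpha\sqrt{\log N})$.

Since $\frac13\le\alpha<\frac12$, the resulting $N$-point set satisfies
$$D(P,\mu)\lesssim N^\alpha\big(K^{6d^2}+K^{-1/6}\sqrt{\log N}\big)\lesssim N^\alpha\Big((\log N)^{\frac6{13}}+(\log N)^{\frac12-\frac1{78d^2}}\Big).$$
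This proves Proposition 7 and Theorem 2. ∎

## 5. Small discrepancy forces small entropy

### 5.1. A Gaussian width estimate

**Lemma 10.** Let $u$ be a random vector with $|u|\le1$ in a finite-dimensional real Hilbert space $H$. Let $u'$ be an independent copy, and let $\Sigma=\mathbb E\,u\otimes u$. Let $\mathcal F\subset H$ satisfy $|f|\le M$ and $|\langle f,u\rangle|\le A$ for all $f\in\mathcal F$ and all values of $u$. If $g$ is a standard Gaussian vector in $H$ and $L\ge1$, then
$$\mathbb E\sup_{f\in\mathcal F}\langle g,\Sigma f\rangle\le\frac AL+2Me^{L^2/4}\big(\mathbb E\langle u,u'\rangle^4\big)^{1/2}.$$

*Proof.* Let $\xi$ be a standard normal variable. Put
$$a=\mathbb E|\xi|1_{|\xi|>L}=\sqrt{2/\pi}\,e^{-L^2/2},\qquad s(t)=a^{-1}\operatorname{sgn}(t)1_{|t|>L},\qquad r(t)=s(t)-t.$$
Since $\mathbb P(|\xi|>L)\le a/L$, we have
$$\mathbb E|s(\xi)|\le1/L,\qquad\mathbb E\,\xi r(\xi)=0,\qquad\mathbb E\,r(\xi)^2\le\mathbb E\,s(\xi)^2\le2e^{L^2/2}.$$
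The function $r$ is odd and orthogonal to $\xi$, so its Hermite expansion contains only degrees at least $3$. Hence jointly Gaussian standard normal variables $Z,Z'$ with correlation $\varrho$ satisfy
$$|\mathbb E\,r(Z)r(Z')|\le2e^{L^2/2}|\varrho|^3.\tag{8}$$

For fixed $u$ and $g$, let
$$s_u=\mathbb E_\xi\,s\big(\langle g,u\rangle+\sqrt{1-|u|^2}\,\xi\big),$$
and define $r_u$ in the same way. Then $\langle g,u\rangle=s_u-r_u$ and $\mathbb E_g|s_u|\le1/L$. For every $f\in\mathcal F$,
$$\langle g,\Sigma f\rangle=\mathbb E_u\,(s_u-r_u)\langle f,u\rangle\le A\,\mathbb E_u|s_u|+M\,|\mathbb E_u\,r_uu|.$$
Apply (8) with $\varrho=\langle u,u'\rangle$, using independent copies of $\xi$ for $u$ and $u'$. This gives
$$\mathbb E_g|\mathbb E_u\,r_uu|^2=\mathbb E_{u,u'}\big[\langle u,u'\rangle\,\mathbb E_g\,r_ur_{u'}\big]\le2e^{L^2/2}\,\mathbb E\langle u,u'\rangle^4.$$
Take expectations in $g$ in the previous inequality and use the Cauchy–Schwarz inequality. ∎

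### 5.2. The entropy bound

Let $m$ be a large integer, and put $n=m^d$ and
$$\psi(x)=2\cos(8\pi mx_1)F_m(x),\qquad x\in\mathbb T^d.$$
Then
$$\int\psi=0,\qquad\|\psi\|_1\le2,\qquad\|\psi\|_\infty\le2n,\qquad\|\psi\|_2^2\asymp n,\qquad\|\nabla\psi\|_1\lesssim m,$$
the last by Bernstein's inequality.

**Proposition 11.** For all $t,\eta>0$, the set
$$\mathcal F_t=\Big\{\nu*\psi:\ \nu\text{ a signed measure on }\mathbb T^d,\ \|\nu\|_*\le t\,m^{-\frac{d+1}2}\sqrt{\log m}\Big\}$$
can be covered by at most $\exp(Cnt^2/\eta^2)$ balls of radius $\eta$ in $L^2(\mathbb T^d)$.

*Proof.* **Test functions.** Put $\varphi(x)=2\cos(8\pi mx_1)F_{2m}(x)$. Then $\int\varphi=0$ and $\|\varphi\|_1\le2$. The support of $\widehat\varphi$ consists of $O(n)$ frequencies, all of size $\asymp m$. On the support of $\widehat\psi$ we have $\widehat\varphi\ge2^{-d}$.

Let $H$ be the space of real trigonometric polynomials with frequencies in the support of $\widehat\varphi$. Let $B$ be a random ball with uniform centre and an independent uniform radius $r\in[\frac1{10},\frac15]$. Put
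$$u=\kappa\sqrt m\;1_B*\varphi\in H.$$
By (4), $|\widehat u(k)|^2\lesssim\kappa^2/n$. We fix the constant $\kappa>0$ so that $\|u\|_2\le1$ always.

The operator $\Sigma=\mathbb E\,u\otimes u$ is the Fourier multiplier with symbol $\mathbb E|\widehat u(k)|^2$. By (4),
$$\mathbb E|\widehat u(k)|^2\asymp1/n\quad\text{on the support of }\widehat\psi.\tag{9}$$

**The fourth moment.** We claim that
$$\mathbb E\langle u,u'\rangle^4\lesssim n^{-1}m^{-1/10}.\tag{10}$$
Condition on the two radii $r,r'$. Averaging over the centres gives
$$\mathbb E\big[\langle u,u'\rangle^2\mid r,r'\big]=\sum_k|\widehat u(k)|^2|\widehat{u'}(k)|^2\lesssim1/n.$$
The event $|r-r'|<m^{-1/2}$ has probability $O(m^{-1/2})$, and $|\langle u,u'\rangle|\le1$ always. So (10) follows once we show that
$$|\langle u,u'\rangle|\lesssim m^{-1/20}\quad\text{whenever }|r-r'|\ge m^{-1/2}.\tag{11}$$

From (3) and $\int\varphi=0$ we get
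$$|u(y)|\lesssim\sqrt m\,\min\Big(1,\frac1{m\operatorname{dist}(y,\partial B)}\Big).$$
Put $\delta=m^{-9/10}$. The part of $u$ outside the $\delta$-neighbourhood of $\partial B$ has $L^2$ norm $O((m\delta)^{-1/2})=O(m^{-1/20})$. The same holds for $u'$.

It remains to bound the volume of the intersection of the two neighbourhoods. We may work with Euclidean shells, since only $O(1)$ lifts matter. If two such shells meet, their centres are at distance $s\ge|r-r'|-2\delta\ge m^{-1/2}/2$.

Consider one of the concentric spheres that make up the first shell. Membership in the second shell confines the cosine of the angle with the line of centres to an interval of length $O(\delta/s)$. Such a zone has area $O(\sqrt{\delta/s})$. The intersection therefore has volume $O(\delta\sqrt{\delta/s})=O(m^{-11/10})$, and it contributes $O(m^{-1/10})$ to $\langle u,u'\rangle$. This proves (11), and hence (10).

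**Conclusion.** Let $f=\nu*\psi\in\mathcal F_t$. Translates of balls are balls, so
$$|\langle f,u\rangle|\le\kappa\sqrt m\,\|\psi\|_1\|\varphi\|_1\|\nu\|_*\le A:=4\kappa t\sqrt{(\log m)/n}.$$
By (9), $\|f\|_2^2\lesssim n\langle f,\Sigma f\rangle\le nA^2$. Apply Lemma 10 with $L^2=\frac1{10}\log m$ and use (10):
$$\mathbb E\sup_{f\in\mathcal F_t}\langle g,\Sigma f\rangle\lesssim A\Big(\frac1{\sqrt{\log m}}+m^{-1/40}\Big)\lesssim\frac t{\sqrt n}.$$

Sudakov's minoration states that a finite $\zeta$-separated set $S\subset H$ satisfies $\mathbb E\max_{v\in S}\langle g,v\rangle\gtrsim\zeta\sqrt{\log|S|}$. By (9), $\Sigma$ maps an $\eta$-separated subset of $\mathcal F_t$ to a $(c\eta/n)$-separated set. The size $\mathcal N$ of such a subset therefore satisfies
$$\frac\eta n\sqrt{\log\mathcal N}\lesssim\frac t{\sqrt n}.$$
A maximal $\eta$-separated subset gives the required cover. ∎

## 6. Proofs of Theorems 3 and 4

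Take $m=\lceil(C_0N)^{1/d}\rceil$ and $n=m^d$. Choose the constant $C_0$ so that
$$n\ge4dN,\qquad\|\psi\|_2^2\ge5N.$$
Then $n\asymp N$ and $N^{\alpha-1}\asymp m^{-(d+1)/2}$. So for every $t>0$ there is $c>0$ such that, for all $N$-point sets $P$ and probability measures $\mu$,
$$D(P,\mu)\le cN^\alpha\sqrt{\log N}\quad\Longrightarrow\quad(P/N-\mu)*\psi\in\mathcal F_t.\tag{12}$$

### Proof of Theorem 3(a)

Let $X_1,\dots,X_N$ be the points, and put
$$f(x)=\frac1N\sum_i\psi(x-X_i).$$
This is the function in (12) for Lebesgue measure. The hypothesis on the laws gives $\mathbb Ef(x)=0$ and
$$\mathbb Ef(x)^2=\frac{\|\psi\|_2^2}N-\frac1{N^2}\sum_i\big(\mathbb E\psi(x-X_i)\big)^2\ge\frac{\|\psi\|_2^2}N-\|\psi\|_1^2\ge1.$$

The summands of $f(x)$ are independent, are bounded by $2n/N=O(1)$, and have total variance $O(1)$. Hence $\mathbb Ef(x)^4=O(1)$. Hölder's inequality then gives $\mathbb E|f(x)|\ge4\eta$ for a constant $\eta>0$.

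Since $f(x)$ is centred, $\mathbb E|f(x)-a|\ge\frac12\mathbb E|f(x)|$ for every real $a$. Thus $\mathbb E\|f-f_0\|_1\ge2\eta$ for every fixed function $f_0$.

Changing one point changes $\|f-f_0\|_1$ by at most $4/N$. McDiarmid's bounded differences inequality gives
$$\mathbb P(\|f-f_0\|_2\le\eta)\le\mathbb P(\|f-f_0\|_1\le\eta)\le e^{-\eta^2N/8}.$$
By Proposition 11 and a union bound,
$$\mathbb P(f\in\mathcal F_t)\le\exp\big(Cnt^2/\eta^2-\eta^2N/8\big).$$
This is at most $e^{-\eta^2N/16}$ when $t$ is a small enough constant. Now apply (12). ∎

### Proof of Theorem 3(b)

For $y\in[-1,1]^n$, indexed by $l\in\{0,\dots,m-1\}^d$, put
$$\rho_y(x)=1+\frac1{4n}\sum_ly_l\,\psi(x-l/m),\qquad p_y=\rho_y*\psi.$$
Since $\sum_lF_m(x-l/m)=n$, each $\rho_y$ is a probability density with values in $[\frac12,\frac32]$. Also $\|p_y\|_\infty\le1$, and
$$\widehat p_y(k)=\tfrac14\widehat\psi(k)^2\cdot\frac1n\sum_ly_l\,e(-k\cdot l/m).$$

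The frequencies with $|k-(4m,0,\dots,0)|_\infty\le m/2$ include a complete residue system modulo $m$, and $\widehat\psi\ge2^{-d}$ at each of them. The discrete Parseval identity therefore gives
$$\frac{|y-y'|^2}n\lesssim\|p_y-p_{y'}\|_2^2\le2\|p_y-p_{y'}\|_1.\tag{13}$$

Let $0<\eta<1$ be a small constant, to be chosen. The constants $C$ below do not depend on $\eta$. Choose $c$ in (12) for $t=\eta$. Suppose, for a contradiction, that for every $y$ there is an $N$-point set $P_y$ with $D(P_y,\rho_y\,dx)\le cN^\alpha\sqrt{\log N}$. Then
$$p_y=(P_y/N)*\psi-f_y,\qquad f_y\in\mathcal F_\eta.$$
By Proposition 11, each $f_y$ is within $\eta$ in $L^1$ of one of at most $e^{Cn}$ fixed functions.

Round the points of $P_y$ to the grid of mesh $1/\lceil m/\eta\rceil$. Since $\|\nabla\psi\|_1\lesssim m$, this changes $(P_y/N)*\psi$ by $O(\eta)$ in $L^1$. The number of possible rounded multisets is at most
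$$\binom{\lceil m/\eta\rceil^d+N}N\le(C\eta^{-d})^N.$$

Thus $[-1,1]^n$ splits into at most $C^n\eta^{-dN}$ classes, and within each class $\|p_y-p_{y'}\|_1\lesssim\eta$. By (13), each class lies in a Euclidean ball of radius $O(\sqrt{\eta n})$ in $\mathbb R^n$. Such a ball has volume at most $(C\sqrt\eta)^n$. Since $dN\le n/4$, comparing volumes gives
$$2^n\le C^n\eta^{n/2-dN}\le(C\eta^{1/4})^n.$$
This is false for small $\eta$. ∎

### Proof of Theorem 4

The upper bound is (2). For the lower bound, apply Lemma 5 to the density from Theorem 3(b). For large $N$ this gives
$$c'N^\alpha\sqrt{\log N}\le\sum_{j\ge1}2^{-j}\operatorname{disc}(2^jN)$$
with a constant $c'>0$. By (2), the terms with $j>J$ sum to at most
$$CN^\alpha\sqrt{\log N}\sum_{j>J}2^{-j(1-\alpha)}\sqrt{j+1}.$$
Choose the constant $J$ so that this is at most half of the left side above. Since $\operatorname{disc}$ is nondecreasing,
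$$\operatorname{disc}(2^JN)\ge\tfrac12c'N^\alpha\sqrt{\log N}$$
for all large $N$. Monotonicity then gives the lower bound for all large arguments. ∎

## 7. Remarks and open problems

**The anchored $L_2$-discrepancy.** For the normalized $L_2$-discrepancy $\mathcal L_2$ of [KP], the analogue of Theorem 3(a) in expectation is elementary. If $X_i'$ is an independent copy of the $i$-th point of an equal-volume stratified sample, then
$$\mathbb E\mathcal L_2^2=\frac1{2N^2}\sum_i\mathbb E\,\big|[X_i,\mathbf 1]\,\triangle\,[X_i',\mathbf 1]\big|.$$
When $X_i\in[0,\frac12]^d$, this volume is $\gtrsim|X_i-X_i'|$. The density of $X_i'$ is at most $N$, so the conditional mean of this distance is $\gtrsim N^{-1/d}$. Hence $\mathbb E\mathcal L_2^2\gtrsim N^{-1-1/d}$, which is the order attained by jittered sampling.

**The uniform measure.** Theorems 1 and 2 do not determine the true order in (1), where the best lower bound remains $N^\alpha$. For $d=2$, the exponent $1/4$ of the logarithm in Theorem 1 is the one in Hardy's $\Omega$-theorem for the circle problem. It seems possible that $(N\log N)^{1/4}$ is the true order on $\mathbb T^2$.

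**The two-dimensional sphere.** Lemma 8 needs two coordinates besides $x_d$. We have not improved Beck's bound on $\mathbb S^2$.
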